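\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\ddbar}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\NA}{\overline{\mathrm{NA}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Collapsing and Betti numbers]{Collapsing under a lower bisectional curvature bound and an application to Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
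We prove an analogue of Gromov's Betti number theorem for holomorphic bisectional curvature. If a compact K\"ahler $n$-manifold has bisectional curvature at least $-1$, diameter at most $D$ and a nonzero Chern number, then its total Betti number over any field is bounded in terms of $n$ and $D$. There is no lower bound on the volume and no upper bound on the curvature. The result follows from a structure theorem which needs no assumption on Chern numbers: the manifold is an iterated smooth Fano fibration over a K\"ahler manifold with Ricci curvature bounded below, bounded diameter, and volume at least a fixed multiple of $\int(\Ric+(n+1)\omega)^n$. The recent finiteness theorem of Dai and Liu is then applied to the base. The metric on the base is produced by a complex Monge-Amp\`ere equation.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a connected K\"ahler manifold of complex dimension $n$, and let $BK_\omega$ denote its holomorphic bisectional curvature. Positivity of $BK_\omega$ is very restrictive. The compact manifolds with $BK_\omega\geq0$ were classified by Mori \cite{Mori}, Siu-Yau \cite{SY} and Mok \cite{Mok}. Yau conjectured that a complete noncompact manifold with $BK_\omega>0$ is biholomorphic to $\CC^n$. Datar, Pingali and Seshadri \cite{DPS1} proved this for surfaces of bounded positive sectional curvature, using a Monge-Amp\`ere equation to control the Ricci mass $\int_X\Ric(\omega)^n$. They later removed the curvature bound \cite{DPS2} and proved finiteness of the Ricci mass in general \cite{DPS3}. A proof of the whole conjecture has been announced in \cite{OAI}.

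Much less is known when positivity is replaced by a lower bound. We write $BK_\omega\geq-1$ if
$$R(v,\bar v,w,\bar w)\geq-|v|^2|w|^2\qquad\text{for all }v,w\in T^{1,0}X.$$
Gromov \cite{Gr} showed that a lower bound on \emph{sectional} curvature and an upper bound on diameter control all Betti numbers. It is natural to ask whether bisectional curvature is enough. Gromov's proof depends on Toponogov's theorem, which is not available here. The classical Bochner formula handles forms of type $(p,0)$ and $(1,1)$ \cite{BG}, but estimates in all degrees have required bounds on a curvature operator \cite{PW}.

The existing structure theory assumes either a two-sided curvature bound, as in the work of Fang \cite{Fang}, or a lower bound on volume, as in the work of Liu \cite{L2} and Bamler, Cabezas-Rivas and Wilking \cite{BCW}. The strongest result of the second kind is very recent. Dai and Liu \cite{DL} proved that compact K\"ahler manifolds of fixed dimension, with Ricci curvature and volume bounded below and diameter bounded above, have finitely many diffeomorphism types.

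In this paper the volume may tend to zero and the curvature may tend to $+\infty$. The place of the volume is taken by a shifted Ricci mass,
$$\mathcal V(X,\omega):=\int_X\big(\Ric(\omega)+(n+1)\omega\big)^n.$$
If $BK_\omega\geq-1$, the form in brackets dominates $\omega$, so $\mathcal V\geq\int_X\omega^n$. The two quantities can be very different. For instance, if the first factor of $\PP^1\times Z$ is shrunk to a point, the volume tends to zero while $\mathcal V$ stays bounded below.

By a \emph{smooth Fano fibration} we mean a holomorphic submersion of compact K\"ahler manifolds whose fibres are connected Fano manifolds of positive dimension. Our first result says that such fibrations account for all the collapsing that $\mathcal V$ does not detect.

\begin{thm}\label{thm:structure}
Given $n$ and $D$, there is a constant $C$ with the following property. Let $(X,\omega)$ be a compact K\"ahler $n$-manifold with $BK_\omega\geq-1$ and $\diam(X,\omega)\leq D$. Then there is a sequence of smooth Fano fibrations
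$$X=Y_0\longrightarrow Y_1\longrightarrow\cdots\longrightarrow Y_k=Y,\qquad 0\leq k\leq n,$$
such that either $Y$ is a point, or $Y$ has a K\"ahler metric $\omega_Y$ with
$$\Ric(\omega_Y)\geq-C\omega_Y,\qquad \diam(Y,\omega_Y)\leq C,\qquad \int_Y\omega_Y^{\dim Y}\geq C^{-1}\mathcal V(X,\omega),$$
for which $C[\omega_Y]-c_1(Y)$ is nef.
\end{thm}

Applying the theorem of Dai and Liu to $Y$ gives the Betti number bound.

\begin{thm}\label{thm:betti}
Let $(X,\omega)$ be a compact K\"ahler $n$-manifold with $BK_\omega\geq-1$ and $\diam(X,\omega)\leq D$. If some Chern number of $X$ is nonzero, then for every field $\mathbb F$,
$$\sum_i b_i(X;\mathbb F)\leq N(n,D).$$
In fact $X$ is homotopy equivalent to a CW complex with at most $N(n,D)$ cells, and $\pi_1(X)$ belongs to a finite list depending only on $n$ and $D$. The same conclusions hold if the assumption on Chern numbers is replaced by $\mathcal V(X,\omega)\geq v>0$, with bounds depending also on $v$.
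\end{thm}

Theorem \ref{thm:betti} covers every $X$ with $\chi(X)\neq0$ or $\chi(\cO_X)\neq0$, and so every rationally connected $X$. It is not the full analogue of Gromov's theorem. We do not obtain a bound when $\mathcal V$ is arbitrarily small, a case in which all Chern numbers vanish and which includes collapsing flat tori.

The main difficulty is that a holomorphic submersion need not be Riemannian, so that O'Neill's formula gives no information about the base. We do not attempt to pass the bisectional curvature bound to the base. We use a weaker property instead, and show that it does descend. Fix $n$. For a compact K\"ahler manifold $(Y,\omega)$ of dimension $1\leq m\leq n$, put
$$\ka_Y=2\pi c_1(Y),\qquad \mu_\omega=\frac{\omega^m}{\int_Y\omega^m},\qquad \cH(\omega)=\{u\in C^\infty(Y,\RR):\omega+\ddbar u\geq0\}.$$
For $\La\geq1$ we call $\omega$ \emph{$\La$-controlled} if
$$\Ric(\omega)\geq-\La\omega\qquad\text{and}\qquad\min_{c\in\RR}\|u-c\|_{L^{2n}(\mu_\omega)}\leq\La\quad\text{for all }u\in\cH(\omega).$$
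The central new step is the following.

\begin{thm}\label{thm:descent}
Let $\pi:Y\to Y'$ be a holomorphic submersion with connected fibres between compact K\"ahler manifolds, with $1\leq\dim Y'\leq\dim Y\leq n$. Let $\omega$ be a $\La$-controlled metric on $Y$. Suppose that
$$[\omega]=\pi^*\al'+T\ka_Y,$$
where $\al'$ is a K\"ahler class and $0\leq T\leq1/\La$. Then $\al'$ contains a $\La'$-controlled metric $\omega'$ with $\Ric(\omega')\geq-\La\omega'$ and $\diam(Y',\omega')\leq\La'$. Here $\La'$ depends only on $n$ and $\La$.
\end{thm}

Nothing is assumed about the geometry of the fibres. In particular, their diameters need not be small.

Apart from classical results, we use two recent theorems which we cite from preprints. These are the cone theorem for K\"ahler manifolds \cite{HP,Ou} and, for Theorem \ref{thm:betti} only, the finiteness theorem of \cite{DL}. They are stated below as Theorems \ref{thm:cone} and \ref{thm:DL}.

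\section{Construction of a metric on the base}

This section contains the proof of Theorem \ref{thm:descent}. We write $\omega=\sqrt{-1}g_{j\bar k}\,dz^j\wedge d\bar z^k$ and $\Delta u=g^{j\bar k}u_{j\bar k}$. For a smooth volume form $\Omega$, we denote by $\Ric(\Omega)$ the form $-\ddbar\log\Omega$, computed in holomorphic coordinates. It represents $\ka_Y$, and $\Ric(\omega)=\Ric(\omega^m)$.

We first show that controlled metrics have bounded diameter. The idea of using an auxiliary Monge-Amp\`ere equation concentrated on a ball is taken from Fu, Guo and Song \cite{FGS}.

\begin{lem}\label{lem:diam}
If $\omega$ is $\La$-controlled, there is a constant $C=C(n,\La)$ such that $\diam(Y,\omega)\leq C$ and
$$\sup_Yu\leq\int_Yu\,d\mu_\omega+C\qquad\text{for all }u\in\cH(\omega).$$
\end{lem}

\begin{proof}
Write $\mu=\mu_\omega$, fix $x\in Y$, and let $v=\mu(B(x,2))\leq1$. By Cheeger and Colding \cite{CC}, there is a smooth function $0\leq\chi\leq1$, equal to $1$ on $B(x,1)$ and supported in $B(x,2)$, with $|\Delta\chi|\leq C$. Let $f=\chi/(2v)+c_0$, where $c_0\geq1/2$ is chosen so that $\int f\,d\mu=1$. By Yau's theorem \cite{Y}, there is $u\in\cH(\omega)$ with
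$$(\omega+\ddbar u)^m=f\omega^m.$$
The arithmetic-geometric mean inequality gives $m+\Delta u\geq mf^{1/m}$. Choose $c$ with $\|u-c\|_{L^{2n}(\mu)}\leq\La$. By H\"older's inequality,
\begin{align*}
m(2v)^{-1/m}\mu(B(x,1))&\leq\int\chi\,(m+\Delta u)\,d\mu\\
&\leq mv+\int(u-c)\Delta\chi\,d\mu\leq Cv^{1-\frac1{2n}}.
\end{align*}
The Bishop-Gromov inequality gives $\mu(B(x,1))\geq v/C$. Hence $v^{\frac1{2n}-\frac1m}\leq C$, and since $m\leq n$ we get $v\geq1/C$. So the number of disjoint balls of radius $2$ is bounded, and so is the diameter.

The Ricci and diameter bounds give a uniform Sobolev inequality for $\mu$. Let $u\in\cH(\omega)$ have mean zero. Then $\Delta u\geq-m$ and $\|u\|_{L^2(\mu)}\leq2\La$, and Moser iteration gives $\sup u\leq C$.
\end{proof}

The lower Ricci bound on the base comes from the following case of Berndtsson's theorem on direct images.

\begin{thm}[Berndtsson {\cite[Theorem 1.2]{Be}}]\label{thm:berndtsson}
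Let $f:Z\to B$ be a proper holomorphic submersion with connected fibres, where $Z$ is K\"ahler. Let $\Omega$ be a smooth volume form on $Z$ and $b$ a smooth closed real $(1,1)$ form on $B$. If $\Ric(\Omega)+f^*b\geq0$, then $\Ric(f_*\Omega)+b\geq0$.
\end{thm}

To deduce this from \cite{Be}, write $b=\ddbar h$ on a ball in $B$. Then $e^{-f^*h}\Omega$ is a semipositively curved metric on $K_Z^{-1}$, and the induced $L^2$ metric on $f_*(K_{Z/B}\otimes K_Z^{-1})=K_B^{-1}$ is $e^{-h}f_*\Omega$.

\begin{proof}[Proof of Theorem \ref{thm:descent}]
Let $\mu=\mu_\omega$, $\nu=\pi_*\mu$ and $m'=\dim Y'$. Thus $\nu$ is a smooth volume form of mass one on $Y'$. By the $\partial\bar\partial$-lemma,
\begin{equation}\label{eq:rho}
\omega-T\Ric(\omega)=\pi^*\beta+\ddbar\rho,
\end{equation}
where $\rho$ is smooth and $\beta\in\al'$ is a smooth form, not necessarily positive. We are free to replace $(\rho,\beta)$ by $(\rho+\pi^*h,\beta-\ddbar h)$. We use this freedom to arrange that
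\begin{equation}\label{eq:norm}
\pi_*(e^{-\La\rho}\mu)=\nu.
\end{equation}
Since $0\leq1-\La T\leq1$ and $\Ric(\omega)\geq-\La\omega$, we have
$$\Ric(e^{-\La\rho}\mu)=(1-\La T)\Ric(\omega)+\La\omega-\La\pi^*\beta\geq-\La\pi^*\beta.$$
Theorem \ref{thm:berndtsson} and \eqref{eq:norm} now give $\Ric(\nu)\geq-\La\beta$.

The class $\al'$ is K\"ahler. By the theorem of Aubin and Yau \cite{Au,Y}, there is therefore a K\"ahler metric $\omega'=\beta+\ddbar\psi$ such that
$$(\beta+\ddbar\psi)^{m'}=\Big(\int_{Y'}\al'^{\,m'}\Big)e^{\La\psi}\nu.$$
In other words, $\mu_{\omega'}=e^{\La\psi}\nu$. Its Ricci form satisfies
$$\Ric(\omega')=\Ric(\nu)-\La\ddbar\psi\geq-\La\omega'.$$

Next we bound $\psi$ from above, working on $Y$. Put $w=\pi^*\psi-\rho$. Since $\omega-T\Ric(\omega)\leq2\omega$, equation \eqref{eq:rho} shows that for each $u\in\cH(\omega')$,
\begin{equation}\label{eq:lift}
2\omega+\ddbar(w+\pi^*u)\geq\pi^*(\omega'+\ddbar u)\geq0.
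\end{equation}
In particular $w/2\in\cH(\omega)$. Both $e^{\La\psi}\nu$ and $e^{-\La\rho}\mu$ have mass one, so Jensen's inequality gives $\int\psi\,d\nu\leq0$ and $\int\rho\,d\mu\geq0$. Hence $\int w\,d\mu\leq0$, and $w\leq C$ by Lemma \ref{lem:diam}. Using \eqref{eq:norm} again, we obtain
\begin{equation}\label{eq:density}
\mu_{\omega'}=e^{\La\psi}\nu=\pi_*(e^{\La w}\mu)\leq e^{\La C}\nu.
\end{equation}

Finally, let $u\in\cH(\omega')$. By \eqref{eq:lift}, the function $\pi^*u/2$ is the difference of the two elements $(w+\pi^*u)/2$ and $w/2$ of $\cH(\omega)$. So there is a constant $c$ with
$$\|u-c\|_{L^{2n}(\nu)}=\|\pi^*u-c\|_{L^{2n}(\mu)}\leq4\La.$$
Together with \eqref{eq:density}, this shows that $\omega'$ is $\La'$-controlled for some $\La'=\La'(n,\La)$. The diameter bound follows from Lemma \ref{lem:diam}, after increasing $\La'$.
\end{proof}

\section{Proof of Theorem \ref{thm:structure}}

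\subsection{The initial metric is controlled}
The first step of the next proof is a version of Liu's three circle theorem \cite{L1} for $\omega$-plurisubharmonic functions.

\begin{lem}\label{lem:initial}
If $BK_\omega\geq-1$ and $\diam(X,\omega)\leq D$, then $\omega$ is $\La_0$-controlled for some $\La_0=\La_0(n,D)$.
\end{lem}

\begin{proof}
Taking a trace gives $\Ric(\omega)\geq-n\omega$. We may assume that $\diam X<D$. Fix $u\in\cH(\omega)$ and $x\in X$. Put $d=d(x,\cdot)$ and $M(r)=\sup_{B(x,r)}u$. We claim that
\begin{equation}\label{eq:three}
M(2r)-M(r)\leq C\qquad\text{for }0<r\leq D.
\end{equation}

Let $A=1+3\int_0^{2D}se^s\,ds$, and choose $\varphi$ on $(0,2D]$ with
$$\varphi'(t)=\frac{e^{-t}}t\Big(A-3\int_0^tse^s\,ds\Big).$$
Then $0<\varphi'\leq A/t$ and $\varphi''+(1+1/t)\varphi'=-3$. Suppose that $u-\varphi(d)$ has a local maximum at a point $y\neq x$. Let $x_\delta$ lie at a small distance $\delta$ from $x$ on a minimizing geodesic to $y$. The function $d_\delta=\delta+d(x_\delta,\cdot)$ is smooth near $y$, and $d_\delta\geq d$ with equality at $y$. So $u-\varphi(d_\delta)$ also has a local maximum at $y$.

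Let $E=\nabla d_\delta(y)$ and $t=d(y)$, and put $Lh=\nabla^2h(E,E)+\nabla^2h(JE,JE)$. Since $u\in\cH(\omega)$, we have $Lu\geq-2$. The holomorphic sectional curvature is at least $-1$, and $J\dot\gamma$ is parallel along any geodesic $\gamma$. The second variation formula therefore gives
$$Ld_\delta\leq\coth(t-\delta)\leq1+\frac1{t-\delta}.$$
It follows that
$$L\big(u-\varphi(d_\delta)\big)\geq1-\varphi'(t)\Big(\frac1{t-\delta}-\frac1t\Big),$$
which is positive for small $\delta$. This is a contradiction. Thus, if $\{d\geq r\}$ is nonempty, the maximum of $u-\varphi(d)$ on this set is attained on $\{d=r\}$. Hence $M(2r)-M(r)\leq\varphi(2r)-\varphi(r)\leq A\log2$, which proves \eqref{eq:three}.

The function $h=M(2r)-u$ is nonnegative on $B(x,2r)$ and satisfies $\Delta h\leq n$. The weak Harnack inequality under a lower Ricci bound \cite{SC} and \eqref{eq:three} give
$$\frac1{\mu_\omega(B(x,r))}\int_{B(x,r)}|u-M(2r)|\,d\mu_\omega\leq C\Big(\inf_{B(x,r)}h+r^2\Big)\leq C.$$
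So the BMO norm of $u$ is at most $C(n,D)$. The measure $\mu_\omega$ is uniformly doubling, and $X$ is a ball of radius $D$. The John-Nirenberg inequality for doubling measures \cite{Bu} now bounds $u-\int u\,d\mu_\omega$ in $L^{2n}(\mu_\omega)$.
\end{proof}

\subsection{Contracting short rational curves}
Let $Y$ be a compact K\"ahler manifold of dimension $m$. Let $\PP(T_Y)$ be the bundle of one-dimensional quotients of $T_Y$, and put $\zeta=2\pi c_1(\cO(1))$. For a real $(1,1)$ class $\beta$ on $Y$, we say that $T_Y\langle\beta\rangle$ is \emph{nef} if $\zeta+\beta$ is nef on $\PP(T_Y)$. We omit pull-backs when they are clear. Note that $BK_\omega\geq-1$ implies that $T_X\langle[\omega]\rangle$ is nef.

Let $\NA(Y)$ be the closed cone of classes of closed positive currents of bidimension $(1,1)$. It is dual to the nef cone \cite{DP}. We need the K\"ahler version of Mori's cone theorem. Building on work of Cao and H\"oring \cite{CH}, Hacon and P\u aun \cite{HP} proved it assuming a characterization of uniruled K\"ahler manifolds, which was then established by Ou \cite{Ou}.

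\begin{thm}[Hacon-P\u aun, Ou]\label{thm:cone}
Every extremal ray of $\NA(Y)$ on which $K_Y$ is negative is spanned by a rational curve $\Gamma$ with $-K_Y\cdot\Gamma\leq2m$.
\end{thm}

For projective manifolds with nef tangent bundle, the smoothness of extremal contractions goes back to Demailly, Peternell and Schneider \cite{DePS}. In our setting we construct the contraction directly, using chains of rational curves as in \cite{Ca,Ko}.

\begin{lem}\label{lem:contract}
Let $\al$ be a K\"ahler class on $Y$. Let $s\geq0$ and $T>0$ satisfy $2m(s+T)<1$. Suppose that $T_Y\langle\al+s\ka_Y\rangle$ is nef, and that $\eta=\al-T\ka_Y$ is nef but not K\"ahler. Then there are a smooth Fano fibration $\pi:Y\to Y'$ and a nef class $\eta'$ on $Y'$ with $\eta=\pi^*\eta'$. The base $Y'$ may be a point.
\end{lem}

\begin{proof}
\emph{Step 1: a compact family of free curves.} The class $\eta$ vanishes on a nonzero face of $\NA(Y)$, and hence on an extremal ray $R$. On this ray $T\ka_Y=\al$ is positive. By Theorem \ref{thm:cone}, $R$ contains a rational curve. Choose one, $\Gamma$, for which $-K_Y\cdot\Gamma$ is minimal. Then $-K_Y\cdot\Gamma\leq2m$.

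Let $f:\PP^1\to Y$ be any holomorphic map with real homology class $[\Gamma]$. By minimality, $f$ is birational onto its image. Write $f^*T_Y=\bigoplus\cO(a_i)$. Each quotient $\cO(a_i)$ defines a curve in $\PP(T_Y)$, so nefness gives
$$2\pi a_i\geq-(\al+s\ka_Y)\cdot\Gamma=-2\pi(T+s)(-K_Y\cdot\Gamma)>-2\pi.$$
Thus every $a_i$ is nonnegative. Consequently the space of such maps is smooth, and the evaluation map is a submersion.

The nonconstant components of a Gromov limit of such maps have classes in $R$, since $R$ is extremal. By minimality there is only one of them. Dividing by $\mathrm{Aut}(\PP^1)$ and taking a connected component, we obtain a compact complex manifold $\cM$, a $\PP^1$-bundle $q:\cU\to\cM$, and a surjective submersion $e:\cU\to Y$.

\emph{Step 2: the equivalence classes.} Let $V(x)$ be the set of points which can be joined to $x$ by a chain of curves from $\cM$. Let $\cC_1=\cU\times_\cM\cU$, with its two maps to $Y$, and let $\cC_k=\cC_1\times_Y\cdots\times_Y\cC_1$ be the space of chains of length $k$. It is a compact complex manifold, possibly disconnected, and the two endpoint maps $p_0,p_1:\cC_k\to Y$ are submersions. The compact analytic sets $V_k(x)=p_1(p_0^{-1}(x))$ increase with $k$, and their union is $V(x)$.

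The dimension of $V_k(x)$ is the maximal rank of $p_1$ on $p_0^{-1}(x)$. As $p_0$ is a submersion, this is lower semicontinuous in $x$. It is also upper semicontinuous, because $V_k(x)$ is the fibre over $x$ of the compact analytic set $(p_0,p_1)(\cC_k)\subset Y\times Y$. So it does not depend on $x$. Fix $k$ for which it takes its largest value $d\geq1$.

Let $W$ be an irreducible component of $V_k(x)$ of dimension $d$, and let $\widetilde W$ be any irreducible component of $e^{-1}(W)$. Since $e$ is a proper submersion, $e(\widetilde W)=W$. The set $e(q^{-1}(q(\widetilde W)))$ is irreducible, contains $W$, and lies in $V_{k+1}(x)$. By dimension it equals $W$. Hence $W$ contains every curve from $\cM$ that meets it, and so $V(x)\subset W$. We conclude that $V(x)=V_k(x)$, and that this set is irreducible of dimension $d$ for every $x$.

\emph{Step 3: the quotient.} Let $y\in V(x)$, and choose $c\in\cC_k$ with endpoints $x$ and $y$. Take a germ $S$ of an $m$-dimensional submanifold through $c$, transverse to the fibres of both $p_0$ and $p_1$. Then $\phi=p_1\circ(p_0|_S)^{-1}$ is a local biholomorphism sending $x$ to $y$, with $\phi(z)\in V(z)$ for all $z$. So the partition of $Y$ into the sets $V(z)$ has the same local structure at all points of $V(x)$. In particular, $V(x)$ is smooth.

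Now choose $c\in p_0^{-1}(x)$ at which $dp_1$ has rank $d$ on $\ker dp_0$, and let $\sigma$ be a local holomorphic section of $p_1$ through $c$. For $z$ near $p_1(c)$, the subspace $dp_1\big((\ker dp_0)_{\sigma(z)}\big)$ of $T_zV(z)$ has dimension at least $d$, and so equals $T_zV(z)$. Thus the spaces $T_zV(z)$ form a holomorphic subbundle near $p_1(c)$. Using the maps $\phi$, we see that they do so near every point.

The sets $V(x)$ are therefore the leaves of a regular holomorphic foliation. Each leaf $F$ is a rationally chain connected compact K\"ahler manifold. Hence it is projective, simply connected, and has $h^{2,0}(F)=0$ (\cite{Ca}, \cite[Chapter IV]{Ko}, \cite[Chapter 4]{De}). By Reeb stability, the leaf space $Y'$ is a compact complex manifold and the quotient map $\pi$ is a holomorphic submersion.

\emph{Step 4: the classes.} Each fibre $F$ is chain connected by a compact family of irreducible curves. The classes of these curves span $N_1(F)_\RR$ by \cite[IV.3.13.3]{Ko}, and $\eta$ vanishes on all of them. As $h^{2,0}(F)=0$, we get $\eta|_F=0$. So $\ka_F=\al|_F/T$, and $F$ is Fano. Since $H^1(F,\RR)=0$, the Leray spectral sequence gives a unique $\eta'$ with $\eta=\pi^*\eta'$.

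Let $\omega\in\al$ be a K\"ahler form. Then $\pi_*\omega^{d+1}$ is a K\"ahler form on $Y'$, and $\eta'$ has type $(1,1)$ because $\pi^*$ is injective. For $\delta>0$, take a K\"ahler form $\theta_\delta\in\eta+\delta\al$. The positive form $\pi_*(\theta_\delta\wedge\omega^d)$ represents $(\int_F\al^d)\eta'+\delta\pi_*\al^{d+1}$. Letting $\delta\to0$ shows that $\eta'$ is nef.
\end{proof}

\subsection{Positivity and volume on the base}
For a submersion $f:Z\to B$ we write $\ka_f=\ka_Z-f^*\ka_B$. Part (a) of the next lemma is a known consequence of the positivity of direct images (cf.\ P\u aun \cite{Pa}). Part (b) uses Viehweg's fibre product trick \cite{Vi}; see \cite{CP} for related arguments on Fano families.

\begin{lem}\label{lem:volume}
Let $f:Z\to B$ be a smooth Fano fibration, and suppose that $\ka_f+f^*\ell_0$ is K\"ahler for some class $\ell_0$. Let $\ell$ be a real $(1,1)$ class on $B$, and put $L=\ka_f+f^*\ell$.
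\begin{enumerate}
\item[(a)] If $L$ is nef, then so is $\ell$. If $L$ is K\"ahler, then so is $\ell$.
\item[(b)] If $L$ is K\"ahler, then $\int_ZL^{\dim Z}\leq C\int_B\ell^{\dim B}$, where $C$ depends only on $\dim Z$. When $B$ is a point, the integral over $B$ is read as $1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose $L$ is K\"ahler, and let $b$ represent $\ell-\ka_B$. There is a volume form $\Omega$ on $Z$ with $\Ric(\Omega)+f^*b>0$. By Theorem \ref{thm:berndtsson}, $\ell$ has a semipositive representative. The same holds after subtracting a small K\"ahler class from $\ell$, so $\ell$ is K\"ahler. If $L$ is only nef, apply this to $(1-t)\ell+t\ell_0$ and let $t\to0$.

(b) Let $d$ be the fibre dimension and $m'=\dim B$. Fano manifolds of dimension $d$ form a bounded family \cite{KMM}. In particular $\int_F\ka_F^d\leq C(d)$, which settles the case $m'=0$. Boundedness also gives a number $a=a(d)\in(0,1)$ which is smaller than the global log canonical threshold $\mathrm{lct}(F)$ of every such $F$. Moreover $\mathrm{lct}(F^r)=\mathrm{lct}(F)$ for all $r\geq1$ \cite[Lemma 2.29]{CS}. Thus $|\sigma|^{-2a/k}$ is locally integrable for every nonzero holomorphic section $\sigma$ of $K_{F^r}^{-k}$.

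For large $k$, let $E=f_*K_{Z/B}^{-k}$. By Kodaira vanishing this is a vector bundle with fibres $H^0(F,K_F^{-k})$. Let $r$ be its rank, and let $g:Z_r\to B$ be the $r$-fold fibre product of $Z$ over $B$. Choose a form $b\in\ell$ and a smooth metric $e^{-\phi}$ on $K_{Z/B}^{-1}$ with $\ddbar\phi+f^*b>0$.

On a ball in $B$, write $b=\ddbar h$ and choose a holomorphic frame $s_1,\dots,s_r$ of $E$. Then
$$\Phi=\sum_{j=1}^r\phi(z_j)+rh$$
is a smooth plurisubharmonic weight on $K_{Z_r/B}^{-1}$. The determinant $\sigma=\det(s_i(z_j))$ is a section of $K_{Z_r/B}^{-k}$ which does not vanish identically on any fibre. For $\epsilon\geq0$ set
$$\Psi_\epsilon=(1-a)\Phi+\frac ak\log\big(|\sigma|^2+\epsilon e^{k\Phi}\big),\qquad \psi_\epsilon(y)=-\log\int_{g^{-1}(y)}e^{-\Psi_\epsilon}.$$
For $\epsilon>0$ the weight $\Psi_\epsilon$ is smooth and plurisubharmonic, so $\psi_\epsilon$ is plurisubharmonic by Theorem \ref{thm:berndtsson}. These functions decrease to $\psi_0$, which is finite everywhere by the choice of $a$. Hence $\psi_0$ is plurisubharmonic.

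Changing the frame of $E$ by a matrix $G$ adds $\frac ak\log|\det G|^2$ to $\psi_0$. So the functions $\psi_0-(1-a)rh$ are the local weights of a singular metric on $(\det E)^{-a/k}$. It follows that the class
$$(1-a)r\ell-\frac ak\,2\pi c_1(E)$$
contains a closed positive current. By (a), $\ell$ is K\"ahler, and so
$$2\pi c_1(E)\cdot\ell^{m'-1}\leq\frac{kr}a\,\ell^{m'}.$$
As $k\to\infty$, the Grothendieck-Riemann-Roch formula gives
$$r=\frac{k^d\int_F\ka_F^d}{(2\pi)^d\,d!}+O(k^{d-1}),\qquad 2\pi c_1(E)=\frac{k^{d+1}f_*\ka_f^{d+1}}{(2\pi)^d\,(d+1)!}+O(k^d).$$
Therefore
\begin{equation}\label{eq:cm}
f_*\ka_f^{d+1}\cdot\ell^{m'-1}\leq\frac{d+1}a\Big(\int_F\ka_F^d\Big)\ell^{m'}.
\end{equation}

Consider the positive numbers $u_j=\int_ZL^{d+j}\,f^*\ell^{m'-j}$ for $0\leq j\leq m'$. We have $u_0=(\int_F\ka_F^d)\,\ell^{m'}$, and by \eqref{eq:cm},
$$u_1=f_*\ka_f^{d+1}\cdot\ell^{m'-1}+(d+1)u_0\leq(d+1)(1+1/a)u_0.$$
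The Khovanskii-Teissier inequalities for the nef classes $L$ and $f^*\ell$ state that $u_{j-1}u_{j+1}\leq u_j^2$. Hence $u_{m'}\leq(u_1/u_0)^{m'}u_0\leq C\ell^{m'}$, as required.
\end{proof}

Nefness of the twisted tangent bundle also passes to the base, with a small loss.

\begin{lem}\label{lem:nef}
Let $\pi:Y\to Y'$ be a smooth Fano fibration with $\dim Y'\geq1$. Let $\al=\pi^*\al'+T\ka_Y$ be a K\"ahler class, with $T>0$. If $s\geq0$ and $T_Y\langle\al+s\ka_Y\rangle$ is nef, then $T_{Y'}\langle\al'+(s+T)\ka_{Y'}\rangle$ is nef.
\end{lem}

\begin{proof}
Put $s'=s+T$. The surjection $T_Y\to\pi^*T_{Y'}$ embeds $Z=\PP(\pi^*T_{Y'})$ in $\PP(T_Y)$, compatibly with $\zeta$. The projection $f:Z\to\PP(T_{Y'})$ is a smooth Fano fibration, and $\ka_f$ is the pull-back of $\ka_\pi$. The sum of $\al/T$ and a K\"ahler class from $\PP(T_{Y'})$ is a K\"ahler class on $Z$ of the form $\ka_f+f^*\ell_0$. On $Z$, the class
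$$\frac{\zeta+\al+s\ka_Y}{s'}=\ka_f+f^*\Big(\frac{\zeta+\al'+s'\ka_{Y'}}{s'}\Big)$$
is nef. The claim follows from Lemma \ref{lem:volume}(a).
\end{proof}

\subsection{Proofs of Theorems \ref{thm:structure} and \ref{thm:betti}}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Take $\La_0$ from Lemma \ref{lem:initial}, and define $\La_{j+1}=\max\{\La_j,\La'(n,2\La_j)\}$ using Theorem \ref{thm:descent}. Put
$$\tau=\min\Big\{\frac1{2\La_n},\frac1{4n^2}\Big\}.$$
These constants depend only on $n$ and $D$. We construct inductively K\"ahler manifolds $(Y_j,\omega_j)$ of dimension $m_j$, and numbers $0\leq s_j\leq j\tau$ and $0<b_j\leq n+1$. Writing $\al_j=[\omega_j]$ and $\ka_j=\ka_{Y_j}$, we require that:
\begin{enumerate}
\item $\omega_j$ is $\La_j$-controlled;
\item $T_{Y_j}\langle\al_j+s_j\ka_j\rangle$ is nef;
\item $L_j=\ka_j+b_j\al_j$ is K\"ahler, and $\int_{Y_j}L_j^{m_j}\geq c^{\,j}\,\mathcal V(X,\omega)$ with $c=c(n)>0$.
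\end{enumerate}
These hold for $(Y_0,\omega_0)=(X,\omega)$, with $s_0=0$ and $b_0=n+1$.

If $\al_j-\tau\ka_j$ is nef, we stop. Otherwise there is $T\in(0,\tau)$ such that $\al_j-T\ka_j$ is nef but not K\"ahler. The dimension drops at each step, so $j\leq n-1$ and $2m_j(s_j+T)\leq2n^2\tau<1$. Lemma \ref{lem:contract} gives a smooth Fano fibration $\pi:Y_j\to Y_{j+1}$ and a nef class $\eta'$ with $\al_j-T\ka_j=\pi^*\eta'$. If $Y_{j+1}$ is a point, we are done.

If not, choose a K\"ahler form $\theta$ on $Y_{j+1}$ and put $\widetilde\omega=\omega_j+\delta\pi^*\theta$. As $\delta\to0$, this converges smoothly to $\omega_j$. Moreover $\cH(\widetilde\omega)\subset(1+\epsilon)\cH(\omega_j)$ once $\widetilde\omega\leq(1+\epsilon)\omega_j$. So $\widetilde\omega$ is $2\La_j$-controlled for small $\delta>0$. Its class is
$$\widetilde\al=\pi^*\al_{j+1}+T\ka_j,\qquad\text{where }\al_{j+1}:=\eta'+\delta[\theta]\text{ is K\"ahler}.$$
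Since $T\leq1/(2\La_j)$, Theorem \ref{thm:descent} gives a metric $\omega_{j+1}\in\al_{j+1}$ satisfying (1).

The class $\widetilde\al-\al_j$ is nef. Hence (2) and (3) on $Y_j$ remain true with $\widetilde\al$ in place of $\al_j$. Lemma \ref{lem:nef} then gives (2) on $Y_{j+1}$, with $s_{j+1}=s_j+T$. Next, set $b_{j+1}=b_j/(1+b_jT)$. Then
$$\ka_j+b_j\widetilde\al=(1+b_jT)\big(\ka_\pi+\pi^*L_{j+1}\big),$$
and $1+b_jT\leq2$. So Lemma \ref{lem:volume} gives (3) on $Y_{j+1}$.

The process ends after $k\leq n$ steps. Suppose that $Y=Y_k$ is not a point, and put $\omega_Y=\omega_k$. The Ricci and diameter bounds follow from (1) and Lemma \ref{lem:diam}. By the stopping rule $\al_k-\tau\ka_k$ is nef, and hence so is $(n+1+\tau^{-1})\al_k-L_k$. By (3) and the monotonicity of intersection numbers of nef classes,
$$c^{\,k}\,\mathcal V(X,\omega)\leq\int_YL_k^{m_k}\leq(n+1+\tau^{-1})^{m_k}\int_Y\omega_Y^{m_k}.$$
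This is the volume bound.
\end{proof}

For Theorem \ref{thm:betti} we use the following result.

\begin{thm}[Dai-Liu \cite{DL}]\label{thm:DL}
Fix $m$ and positive constants $C$ and $v$. The compact K\"ahler $m$-manifolds with Ricci curvature at least $-C$, diameter at most $C$ and volume at least $v$ have finitely many diffeomorphism types.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
We first check that a nonzero Chern number forces $\mathcal V\geq v(n)>0$. Let $\gamma=\Ric(\omega)+(n+1)\omega$, so that $\gamma\geq\omega$. For a unit vector $w$, the $(1,1)$ form $R(\cdot,\cdot,w,\bar w)+\omega$ is semipositive. The sum of these forms over a unitary frame is $\Ric(\omega)+n\omega\leq\gamma$. Therefore
$$-\gamma\leq R(\cdot,\cdot,w,\bar w)\leq\gamma.$$
By polarization, each entry of the curvature matrix of $T_X$ in a unitary frame has $\gamma$-norm at most $C(n)$. Every product of Chern forms of top degree is then bounded pointwise by $C(n)\gamma^n$. So each Chern number has absolute value at most $C(n)\mathcal V(X,\omega)$. As Chern numbers are integers, the assertion follows.

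Now assume that $\mathcal V(X,\omega)\geq v$, and apply Theorem \ref{thm:structure}. By Theorem \ref{thm:DL}, the manifold $Y$ belongs to a finite list of diffeomorphism types depending only on $n$, $D$ and $v$. By \cite{KMM}, the Fano manifolds of dimension at most $n$ also have finitely many diffeomorphism types. Each map $Y_j\to Y_{j+1}$ is a smooth fibre bundle. If the base and the fibre of a bundle are homotopy equivalent to CW complexes with $N_1$ and $N_2$ cells, then the total space is homotopy equivalent to one with $N_1N_2$ cells. Applying this at most $n$ times bounds the number of cells for $X$, and hence its total Betti number over every field. Finally, the fibres are simply connected, so $\pi_1(X)\cong\pi_1(Y)$.
\end{proof}

\begin{rem}
With no assumption on $\mathcal V$, Theorem \ref{thm:structure} still reduces the bound on the number of cells to the base $Y$. Since $C[\omega_Y]-c_1(Y)$ is nef, the average scalar curvature of $\omega_Y$ is bounded, although that of $\omega$ need not be. To obtain the full analogue of Gromov's theorem, it remains to control the topology of these bases when their volume tends to zero.
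\end{rem}

\end{document}
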